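\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\hy}{\hat y}
\newcommand{\rr}{\langle r\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diag}{diag}

\title[$SU(2)$ Yang--Mills connections in high dimensions]
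{Infinitely many $SU(2)$ Yang--Mills connections on spheres and projective spaces of arbitrarily high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Yang--Mills equation
\[
d_A^*F_A=0
\]
with structure group $SU(2)$ above the critical dimension four. On round spheres of large dimension, the available constructions need a structure group that grows with the dimension. We prove that, for every $n\ge5$, the trivial $SU(2)$-bundle over $S^n$ carries smooth irreducible solutions of arbitrarily large energy. The same holds over $\C P^m$ for $m\ge3$, over $\HH P^m$ for $m\ge2$, and over all but finitely many compact classical groups. The solutions are equivariant under a circle action of large weight. They concentrate on a submanifold of codimension three, with the profile of the Prasad--Sommerfield monopole.
\end{abstract}

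\maketitle

\section*{Introduction}
\setcounter{section}{1}

This paper is about smooth solutions of the \emph{Yang--Mills equation}
\begin{equation}\label{eq:YM}
d_A^*F_A=0\qquad\text{on }M,
\end{equation}
where $M$ is a closed Riemannian manifold of dimension $n$ and $A$ is a connection on a principal $SU(2)$-bundle. They are the critical points of
\[
\YM(A)=\frac12\int_M|F_A|^2\,d\!\vol .
\]
Here $|F|^2=\sum_{i<j}|F_{ij}|^2$, and $\mathfrak{su}(2)$ is identified with Euclidean $\R^3$ so that the bracket is the cross product. We call $A$ \emph{irreducible} if its holonomy group is all of $SU(2)$. The round sphere is the basic case, because solutions on $S^n$ give the tangent cones with an isolated singularity in the regularity theory in dimension $n+1$, see \cite{Tian}.

For $n\le4$ many solutions are known. R\aa de \cite{Rade} found solutions of arbitrarily large energy on $S^3$. On $S^4$ there are the instantons and the non-minimal solutions of \cite{SSU,SadunSegert}. For $n\ge5$ the equation is supercritical, and no non-flat solution on $S^n$ is weakly stable \cite{BL}, so minimization cannot produce one.

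There are two main sources of examples in these dimensions. The first is reduction to algebraic or ordinary differential equations. It gives the homogeneous solutions, such as the Levi-Civita connection, and the cohomogeneity one solutions of Gastel \cite{Gastel}. Their structure groups grow with $n$. The second is a first order equation. For instance, a stable holomorphic bundle of rank two over $\C P^m$ carries a Hermitian Yang--Mills connection \cite{UY}, whose trace-free part pulls back to an $SU(2)$ solution on $S^{2m+1}$. This covers $S^5$, $S^7$ and, by means of the Horrocks--Mumford bundle \cite{HM}, also $S^9$. However, no indecomposable holomorphic bundle of rank two is known for $m\ge5$, and Hartshorne \cite{Hartshorne} conjectured that there is none for $m\ge7$.

To our knowledge, it has been an open problem whether every sphere $S^n$, $n\ge5$, carries even one non-flat $SU(2)$ solution of \eqref{eq:YM}. We show that there are always infinitely many.

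\begin{Th}\label{th:main}
Let $M$ be one of the spaces
\begin{gather*}
S^n\ (n\ge5),\qquad \C P^m\ (m\ge3),\qquad \HH P^m\ (m\ge2),\\
SO(l)\ (l\ge6),\qquad SU(l)\ (l\ge4),\qquad Sp(l)\ (l\ge3)
\end{gather*}
with its symmetric metric. For every sufficiently large even integer $k$, the trivial $SU(2)$-bundle over $M$ carries a smooth irreducible solution $A_k$ of \eqref{eq:YM}, and $\YM(A_k)/k$ has a finite positive limit as $k\to\infty$.
\end{Th}

In particular, the analogue of Hartshorne's conjecture for the second order equation is false: every $\C P^m$, $m\ge3$, carries Yang--Mills connections of rank two that do not split. We also obtain the following consequences.

\begin{Cor}\label{cor}
Let $n\ge5$.
\begin{itemize}
\item[(a)] A compact connected Lie group is the structure group of a non-flat Yang--Mills connection over $S^n$ if and only if it is not abelian.
\item[(b)] On $\R^{n+1}$ there are stationary, dilation invariant $SU(2)$ Yang--Mills connections that are singular exactly at the origin and have arbitrarily large density there.
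\end{itemize}
\end{Cor}

Theorem \ref{th:main} follows from a general criterion, for which we need the assumptions below. We regard $\R^2$ as $\R^2\times\{0\}\subset\R^3$, and $O(2)$ as the isometry group of $\R/2\pi\Z$.
\begin{itemize}
\item[(G1)] $M$ is closed and connected, $n\ge5$, and $\Ric>0$. A compact Lie group $G$ acts on $M$ by isometries, and $\sigma\colon G\to O(2)$ is a surjective homomorphism. We write $\sigma(g)t=s_gt+t_g$ with $s_g=\pm1$, and set $R_g:=\diag(1,1,s_g)$ and $G^+:=\{g:s_g=1\}$.
\item[(G2)] There are a smooth map $\Psi\colon M\to\R^3$ with $\Psi\circ g=R_g\Psi$ for all $g\in G$, and an open ball $\cB\subset\R^3$ centred at a point $p_0\in\R^2$, such that each $p\in\cB$ is a regular value and $\Gamma_p:=\Psi^{-1}(p)$ is a single $G^+$-orbit.
\item[(G3)] On $U:=\Psi^{-1}(\cB)$ there is a smooth map $\psi\colon U\to\R/2\pi\Z$ with $\psi\circ g=s_g\psi+t_g$ for all $g\in G$ and $\langle d\psi,d\Psi_i\rangle=0$ for $i=1,2,3$.
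\item[(G4)] Let $v(p)$ be the $(n-4)$-dimensional volume of $\Sigma_p:=\Gamma_p\cap\{\psi=0\}$. Then $p_0$ is a nondegenerate critical point of $v\colon\cB\cap\R^2\to\R$.
\end{itemize}
Since $\sigma$ is onto, $d\psi$ does not vanish on $\Gamma_p$, so $\Sigma_p$ is a submanifold of codimension four.

\begin{Th}\label{th:general}
Assume (G1)--(G4). For every sufficiently large even $k$ there is a smooth irreducible solution $A_k$ of \eqref{eq:YM} on an $SU(2)$-bundle $P_k\to M$, such that
\begin{equation}\label{eq:conc}
\frac1{2k}|F_{A_k}|^2\,d\!\vol\ \rightharpoonup\ \frac{8\pi^2v(p_0)}{\vol(\Gamma_{p_0})}\,\mathcal H^{n-3}|_{\Gamma_{p_0}}\qquad\text{as }k\to\infty .
\end{equation}
The bundle $P_k$ is pulled back from the orbit space $M/\ker\sigma$.
\end{Th}

The proof places a monopole of mass proportional to $k$ in the normal spaces of $\Gamma_p$. Its Higgs field is the component of the connection along $d\psi$. The link between the weight of a circle action and the mass of a monopole goes back to Atiyah \cite{Atiyah} and also underlies \cite{SSU}. Away from $\Gamma_p$, equivariance acts on the non-abelian part of a perturbation as a potential of order $k^2/|X|^2$, where $X$ generates the circle action (Lemma \ref{lem:mass}). This rests on two facts that are used for the curl-curl equation in \cite[Lemmas 2.4 and 3.2]{GMS}: the modulus of an equivariant field is invariant, and the rotation of the field produces an inverse square potential. We can therefore estimate by the scalar maximum principle, uniformly up to the singular orbits. Since we work in supremum norms, the supercritical dimension causes no loss.

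The closest earlier constructions are those of Brendle \cite{Brendle} and Badran \cite{Badran}. Brendle glues instantons along a minimal submanifold of codimension four, subject to a balancing condition that includes an equation for the size of the instantons. We use his gauge-fixed form of \eqref{eq:YM}. In our setting the size is fixed by $k$, so no such equation appears. Badran glues monopoles along minimal submanifolds of codimension three and solves the Yang--Mills--Higgs equations, with a Higgs potential if $M$ is closed. As in his work and in \cite{JT}, we estimate separately the components parallel and orthogonal to the Higgs field. Like him, we use a global defining map with values in $\R^3$. The finite dimensional reduction follows a standard scheme, see e.g.\ \cite{dPFM}.

Section \ref{sec:approx} contains the approximate solutions and Section \ref{sec:linear} the linear estimates. Theorem \ref{th:general} is proved in Section \ref{sec:general}, and Theorem \ref{th:main} and Corollary \ref{cor} in Section \ref{sec:classical}.

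\section{An approximation result}\label{sec:approx}

For a connection $A$ and a $1$-form $a$ with values in the adjoint bundle, the Weitzenb\"ock formula gives
\begin{equation}\label{eq:expand}
d_{A+a}^*F_{A+a}+d_{A+a}d_A^*a=d_A^*F_A+L_Aa+Q(a),
\end{equation}
where, in an orthonormal frame,
\begin{equation}\label{eq:L}
(L_Aa)_j=(\nabla^*\nabla a)_j+\sum_i\Ric_{ij}a_i+2\sum_i[F_{ij},a_i],
\end{equation}
and $Q(a)$ is a sum of contractions of $[a,\nabla a]$ and $[a,[a,a]]$. The operator $L_A$ is formally self-adjoint.

We first recall the monopole of \cite{PS}, see also \cite{JT}. For $y\in\R^3$ put $r=|y|$, $\hy=y/r$, $\rr=(1+r^2)^{1/2}$, and
\[
H(r):=\coth r-\frac1r,\qquad J(r):=\frac r{\sinh r}.
\]
Then
\[
\bA:=-(1-J)\,\hy\times d\hy+H\hy\,dy_4
\]
is a smooth connection on $\R^4=\R^3\times\R$. Its curvature $\bF$ is anti-self-dual for a suitable orientation, so $\bA$ solves \eqref{eq:YM}. With $w:=\frac12|\bF|^2$ and the standard basis $e_1,e_2,e_3$ of $\R^3$,
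\begin{equation}\label{eq:model}
\sum_\gamma\langle\bF_{\alpha\gamma},\bF_{\beta\gamma}\rangle=w\,\delta_{\alpha\beta},\qquad
\int_{\R^3}w\,dy=4\pi,\qquad \bF_{i4}(0)=\tfrac13e_i .
\end{equation}
Where $r>0$, we split every $\R^3$-valued tensor as $u=u^0\hy+u^\perp$ with $u^0:=\langle u,\hy\rangle$. The section $\hy$ is parallel for the connection $-\hy\times d\hy+(1-1/r)\hy\,dy_4$. For $r\ge1$, this connection differs from $\bA$ by a form that is $O(e^{-r})$ with all its derivatives. Hence
\begin{equation}\label{eq:decay}
|\nabla^l\bF|\le C_l\rr^{-2-l},\qquad|(\nabla^l\bF)^\perp|\le C_le^{-3r/4}\qquad(l\ge0).
\end{equation}
Set $\bZ_\alpha:=\sum_\beta\bF_{\alpha\beta}\,dy_\beta$ for $1\le\alpha\le4$. We also regard $\bA$ as a connection on $\R^n=\R^4\times\R^{n-4}$.

\begin{Lem}\label{lem:kernel}
We have $L_\bA\bZ_\alpha=0$. Conversely, let $a=\sum_{\alpha=1}^na_\alpha\,dy_\alpha$ solve $L_\bA a=0$ on $\R^n$, with coefficients that depend only on $y\in\R^3$. Suppose that $|a|+|\nabla a|\to0$ as $r\to\infty$ and that $a^\perp$ decays exponentially. Then $a$ is a linear combination of $\bZ_1,\dots,\bZ_4$.
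\end{Lem}

\begin{proof}
On $\R^4$ let $\cD:=(d_\bA^*,\sqrt2\,d_\bA^+)$. Since $\bF^+=0$, we have the standard identities $\cD^*\cD=L_\bA$ and $\cD\cD^*=\nabla^*\nabla$. The Yang--Mills equation gives $d_\bA^*\bZ_\alpha=0$, and the Bianchi identity gives $d_\bA\bZ_\alpha=\nabla_\alpha\bF$. Thus $\cD\bZ_\alpha=0$.

We use the following known result, see \cite{Taubes} and \cite[Chapter 3]{AH}: at an $SU(2)$ monopole of charge $d$, the solutions of $\cD a=0$ that are independent of $y_4$ and lie in $L^2(\R^3)$ form a space of real dimension $4d$. Here $d=1$, so by \eqref{eq:model} this space is spanned by the $\bZ_\alpha$.

Let $a$ be as in the statement. If $u=u(y)$ solves $\nabla^*\nabla u=0$ and tends to $0$ at infinity, then $|u|^2$ is subharmonic on $\R^3$, so $u=0$. This shows first that $a_\alpha=0$ for $\alpha\ge5$, and then that $\cD a=0$.

It remains to prove that $a^0\in L^2(\R^3)$. Let $\cD_0:=(d^*,\sqrt2\,d^+)$ act on real forms, and let $\zeta(r)$ be smooth, equal to $0$ near $0$ and to $1$ for $r\ge1$. Since $\nabla\hy=O(e^{-r})$ for $r\ge1$, the form $f:=\cD_0(\zeta a^0)$ is $O(e^{-r})$. As $\cD_0^*\cD_0=-\Delta$ and $a^0\to0$, Liouville's theorem gives $\zeta a^0=\cD_0^*\big((4\pi r)^{-1}*f\big)=O(r^{-2})$.
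\end{proof}

Until the end of Section \ref{sec:general} we assume (G1)--(G4). Fix a closed disc $D\subset\cB\cap\R^2$ centred at $p_0$ that contains no other critical point of $v$. Fix a concentric open ball $\cB'$ with $D\subset\cB'\Subset\cB$, and put $U':=\Psi^{-1}(\cB')$. Choose smooth $G$-invariant functions $\chi,\chi_0\colon M\to[0,1]$ with the following properties: $\chi$ has compact support in $U$ and equals $1$ on $U'$, while $\chi_0$ has compact support in $U'$ and equals $1$ near $\Psi^{-1}(D)$.

Let $p\in D$ and let $k$ be large and even. All constants below are independent of $p$ and $k$. The length $|d\psi|$ and the matrix $(\langle d\Psi_i,d\Psi_j\rangle)$ are constant on the orbit $\Gamma_p$. Let $S_p$ be the inverse square root of this matrix. It commutes with every $R_g$, and so it preserves $\R^2$. Define
\[
\eps:=\big(k\,|d\psi|_{\Gamma_p}\big)^{-1},\qquad y:=\eps^{-1}S_p(\Psi-p)\colon M\to\R^3,\qquad y_4:=k\psi .
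\]
Thus $\eps$ is comparable to $1/k$, and $r$ and $\hy$ become functions on $M$ and on $M\setminus\Gamma_p$.

\emph{From now on the metric of $M$ is multiplied by $\eps^{-2}$, unless we refer to the original metric.} This does not affect \eqref{eq:YM}. The function $r$ is comparable to the distance from $\Gamma_p$. We have $r\le C/\eps$ everywhere, and $r\ge1/(C\eps)$ where $\chi_0\ne1$. On the support of $\chi$,
\begin{equation}\label{eq:metric}
g^{\alpha\beta}:=\langle dy_\alpha,dy_\beta\rangle=\delta_{\alpha\beta}+O(\eps r),\qquad|\nabla^ldy_\alpha|\le C_l\eps^l\qquad(1\le\alpha,\beta\le4).
\end{equation}
For $\alpha\le3$ the second estimate holds on all of $M$.

We integrate with respect to $d\nu:=d\!\vol/\vol(\Gamma_p)$ and write $(\cdot,\cdot)$ for the scalar product in $L^2(\nu)$. A $G^+$-invariant function $u$ on $U'$ is a function of $y$, and the coarea formula gives
\begin{equation}\label{eq:coarea}
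\int_{U'}u\,d\nu=\int_{y(U')}u(y)\big(1+O(\eps r)\big)\,dy .
\end{equation}
Since also $\nu(M)\le C\eps^{-3}$, we obtain
\begin{equation}\label{eq:int}
\int_M\rr^{-\theta}d\nu\le C_\theta\quad(\theta>3),\qquad
\int_M\rr^{-\theta}d\nu\le C_\theta\,\eps^{\theta-3}\quad(0\le\theta<3).
\end{equation}

As $k$ is even, the map
\[
h:=\exp(k\psi\,\hy)\colon U\setminus\Gamma_p\to SU(2)
\]
is well defined. Let $P_{k,p}$ be the bundle with an \emph{inner} trivialization over $U'$ and an \emph{outer} trivialization over $M\setminus\Gamma_p$, with transition function $h$. Let $E$ be its adjoint bundle; a section with inner expression $u$ has outer expression $\Ad_hu$. In particular, $\hy$ is a section of $E$ over $M\setminus\Gamma_p$, and the splitting $u=u^0\hy+u^\perp$ is defined there.

We define a connection $A=A_{k,p}$ by $A:=(y,y_4)^*\bA$ in the inner trivialization, and by $A:=A'+b$ in the outer one, where
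\begin{equation}\label{eq:outer}
A':=-\hy\times d\hy-\chi\,(1-H)\,\hy\,dy_4,\qquad b:=\chi J\Ad_h(\hy\times d\hy).
\end{equation}
The two definitions agree on $U'\setminus\Gamma_p$. Indeed, $\hy$ is parallel for $-\hy\times d\hy$, so $h$ transforms this connection into $-\hy\times d\hy-\hy\,dy_4$. Note that $\hy$ is also parallel for $A'$. For $r\ge1$, the form $b$ is $O(e^{-r})$ with all its derivatives.

An element $g\in G$ acts from $E_x$ to $E_{gx}$ by the rotation
\begin{equation}\label{eq:action}
s_gR_g\quad\text{(inner)},\qquad s_gR_g\circ\Ad_{\exp(ks_gt_g\hy(x))}\quad\text{(outer)}.
\end{equation}
The relations $y\circ g=R_gy$ and $\psi\circ g=s_g\psi+t_g$ show that these formulas agree on the overlap and define an action. This action preserves $A$, $A'$ and the splitting of $E$. We set
\[
\cE:=d_A^*F_A,\qquad L:=L_A,\qquad Z_j:=\chi_0\,(y,y_4)^*\bZ_j\quad(j=1,2),
\]
the last formula being read in the inner trivialization. The forms $\cE$, $Z_1$ and $Z_2$ are $G$-invariant.

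\begin{Prop}\label{prop:approx}
On $M$ we have $|F_A|+|Z_j|\le C\rr^{-2}$ and
\begin{equation}\label{eq:errors}
|\cE|\le C\eps\rr^{-2},\qquad|\cE^\perp|\le C\eps e^{-r/2},\qquad|LZ_j|\le C\eps\rr^{-3}.
\end{equation}
Moreover,
\begin{equation}\label{eq:force}
(\cE,Z_j)=-4\pi\eps\,\big(S_p^{-1}\nabla\log v(p)\big)_j+O(\eps^{3/2}),\qquad j=1,2.
\end{equation}
\end{Prop}

\begin{proof}
Outside $U'$, the function $r$ is comparable to $1/\eps$. There $F_{A'}=f\hy$ for a real $2$-form $f$ with $|f|\le C\eps^2$ and $|\nabla f|\le C\eps^3$. The contribution of $b$ is $O(e^{-r})$, and $Z_j=0$. This gives the pointwise estimates outside $U'$.

On $U'$ we have $F_A=(y,y_4)^*\bF$. Summing over repeated indices, we get
\[
-\cE=g^{\gamma\alpha}(\nabla_\gamma\bF_{\alpha\beta})\,dy_\beta
+\bF_{\alpha\beta}\big(\Delta y_\alpha\,dy_\beta+\nabla_{\grad y_\alpha}dy_\beta\big).
\]
Since $\nabla_\alpha\bF_{\alpha\beta}=0$, the estimates for $\cE$ and $\cE^\perp$ follow from \eqref{eq:decay} and \eqref{eq:metric}. In the same way, $L_\bA\bZ_j=0$ yields
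\[
|LZ_j|\le C\eps r\big(|\nabla^2\bF|+|\bF|^2\big)+C\eps|\nabla\bF|+C\eps^2|\bF|\le C\eps\rr^{-3}.
\]

To prove \eqref{eq:force}, let $V:=\chi_0\grad y_j$. Then $Z_j-\iota_VF_A=O(\eps\rr^{-1})$. By \eqref{eq:int} with $\theta=5/2$, the integral of $\eps^2\rr^{-3}$ is $O(\eps^{3/2})$, so $(\cE,Z_j)=(\cE,\iota_VF_A)+O(\eps^{3/2})$. The Bianchi identity and integration by parts give
\begin{equation}\label{eq:stress}
(d_A^*F_A,\iota_VF_A)=(T,\nabla V),\qquad T_{il}:=\sum_m\langle F_{im},F_{lm}\rangle-\frac12|F_A|^2\delta_{il}.
\end{equation}
Let $\Pi$ be the orthogonal projection onto the common kernel of $dy_1,\dots,dy_4$. By \eqref{eq:model} and \eqref{eq:metric}, on $U'$ we have
\[
T=-w\,\Pi+O(\eps\rr^{-3}),\qquad|\nabla V|\le C\eps,\qquad\langle\Pi,\nabla V\rangle=\lambda+O(\eps^2r),
\]
where $\lambda$ is the constant value of $\langle\Pi,\nabla V\rangle$ on the orbit $\Gamma_p$. Hence $(T,\nabla V)=-4\pi\lambda+O(\eps^{3/2})$ by \eqref{eq:model}, \eqref{eq:coarea} and \eqref{eq:int}.

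The flow of $V$ commutes with $G$ and, by (G3), preserves $\psi$. It therefore maps $\Sigma_p$ onto $\Sigma_{p(t)}$, where $p(t)\in\R^2$ and $p'(0)=\eps S_p^{-1}e_j$. The function $\langle\Pi,\nabla V\rangle$ is the divergence of $V$ along $\Sigma_p$. By the first variation formula for the volume,
\[
\lambda=\frac d{dt}\Big|_{t=0}\log v(p(t))=\eps\big(S_p^{-1}\nabla\log v(p)\big)_j .\qedhere
\]
\end{proof}

\section{The linear problem}\label{sec:linear}

Let $\nabla'$ denote the covariant derivative of $A'$. The first lemma is where the large weight is used. It also applies at the singular orbits of $G$.

\begin{Lem}\label{lem:mass}
There is $c_0>0$ with the following property for large $k$. If $u$ is a $G$-invariant $E$-valued $1$-form of class $C^1$ on $M\setminus\Gamma_p$ and $u^0=0$, then
\[
|\nabla'u|^2\ge\big|d|u|\big|^2+c_0|u|^2\qquad\text{wherever }r\ge2\text{ and }u\ne0 .
\]
\end{Lem}

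\begin{proof}
Choose a one-parameter subgroup $g(t)$ of $G$ with $t_{g(t)}=t$, and let $X$ be its Killing field. Then $dy(X)=0$ and $dy_4(X)=k$. In the rescaled metric, $|X|\le Ck$ and $|\nabla X|\le C$.

In the outer trivialization, invariance under \eqref{eq:action} says that the Lie derivative of $u$ along $X$ is $k\,\hy\times u$. By \eqref{eq:outer},
\[
\nabla'_Xu=k\big(1-\chi(1-H)\big)\,\hy\times u-u(\nabla_{\cdot}X).
\]
For $r\ge2$ we have $\frac12\le H\le1$, so $|\nabla'_Xu|\ge(k/2-C)|u|$. At a point where $u\ne0$, it follows that $X\neq0$ and $|\nabla'_{X/|X|}u|^2\ge c_0|u|^2$. On the other hand, $X|u|=0$, because $|u|$ is invariant. We conclude by applying Kato's inequality in the directions orthogonal to $X$.
\end{proof}

For $r\ge2$ we have $|dr|+|\Delta r|\le C$. We may thus fix $\gamma\in(0,\frac14]$ such that
\begin{equation}\label{eq:gamma}
\Delta e^{-\gamma r}\le\tfrac14c_0\,e^{-\gamma r}\qquad\text{for }r\ge2 .
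\end{equation}
Taking essential suprema over $M\setminus\Gamma_p$, we define
\begin{gather*}
\|a\|_0:=\sup\big(\rr^{1/4}|a|+e^{\gamma r}|a^\perp|\big),\qquad\|a\|_1:=\|a\|_0+\|\nabla a\|_0,\\
\|f\|_*:=\sup\big(\rr^{9/4}|f|+e^{\gamma r}|f^\perp|\big).
\end{gather*}
Let $\cX$ be the space of $G$-invariant $E$-valued $1$-forms of class $W^{2,2n}$. It embeds compactly into $C^1$.

\begin{Lem}\label{lem:outer}
There are $\varrho,C>0$ such that, for large $k$, every $a\in\cX$ with $La$ bounded satisfies
\[
\|a\|_1\le C\Big(\|La\|_*+\sup_{r\le\varrho}|a|\Big).
\]
\end{Lem}

\begin{proof}
The operator $L':=L_{A'}$ preserves the splitting of $E$ and acts on $a^0$ as $\nabla^*\nabla+\Ric$. For $r\ge1$,
\begin{equation}\label{eq:LL}
|L'a-La|\le Ce^{-r}(|a|+|\nabla a|),\qquad|F_{A'}|\le Cr^{-2}.
\end{equation}
The rescaled metrics have uniformly bounded geometry. On each ball of a fixed small radius, the connection form is uniformly bounded, with its derivatives, in one of the two trivializations. We apply the interior $W^{2,2n}$ estimates on such balls, first to $L$ and $a$, and then, where $r\ge2$, to $L'$ and $a^\perp$. In view of \eqref{eq:LL}, this gives
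\begin{equation}\label{eq:gradient}
\|a\|_1\le C(\|a\|_0+\|La\|_*).
\end{equation}

Let $\varrho\ge2$ be large, and put
\[
\Lambda:=\|La\|_*+e^{-\varrho/2}\|a\|_1,\qquad \Lambda_0:=\sup_{r\le\varrho}|a| .
\]
In what follows $C$ is independent of $\varrho$. Let $\kappa>0$ be a lower bound for the Ricci curvature of the original metric. We use \eqref{eq:L} and \eqref{eq:LL}, together with Kato's inequality for $a^0$ and Lemma \ref{lem:mass} for $a^\perp$. Almost everywhere on $\{r\ge\varrho\}$ we obtain
\begin{align*}
-\Delta|a^0|+\kappa\eps^2|a^0|&\le C\Lambda r^{-9/4}&&\text{where }a^0\ne0,\\
-\Delta|a^\perp|+\tfrac12c_0|a^\perp|&\le C\Lambda e^{-\gamma r}&&\text{where }a^\perp\ne0 .
\end{align*}

By \eqref{eq:gamma}, $e^{-\gamma r}$ is a barrier for the second inequality. To find a barrier for the first one, we return for a moment to the original metric, and let $d$ be the distance from $\Gamma_p$. Since $\Gamma_p$ has codimension three, $-\Delta d^{-1/4}=(\frac3{16}+O(d))\,d^{-9/4}$ near $\Gamma_p$. Cut off $d^{-1/4}$ inside a small tubular neighbourhood and add a large constant. As $\kappa>0$, the resulting function $\phi_0$ satisfies $(-\Delta+\kappa)\phi_0\ge d^{-9/4}/C$ on $M\setminus\Gamma_p$. In the rescaled metric, $\phi:=\eps^{1/4}\phi_0$ therefore satisfies
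\[
r^{-1/4}/C\le\phi\le Cr^{-1/4},\qquad(-\Delta+\kappa\eps^2)\phi\ge r^{-9/4}/C .
\]

We claim that, on $\{r\ge\varrho\}$,
\[
|a^0|\le(C\Lambda+C_\varrho\Lambda_0)\,\phi,\qquad|a^\perp|\le(C\Lambda+C_\varrho\Lambda_0)\,e^{-\gamma r}.
\]
For a suitable $C_\varrho$ both bounds hold on $\{r=\varrho\}$. On the open set where one of them fails, the corresponding component does not vanish, and the weak maximum principle shows that this set is empty. Thus $\|a\|_0\le C\Lambda+C_\varrho\Lambda_0$. We insert this into \eqref{eq:gradient} and fix $\varrho$ so large that the term $Ce^{-\varrho/2}\|a\|_1$ is absorbed.
\end{proof}

Fix a smooth function $\eta(r)\ge0$ that equals $1$ near $0$ and vanishes for $r\ge1$, and put $W_j:=\eta Z_j$. By \eqref{eq:model} and \eqref{eq:coarea},
\begin{equation}\label{eq:gram}
N_{ij}:=(Z_i,W_j)=\delta_{ij}\int_{\R^3}\eta w\,dy+O(\eps).
\end{equation}
Hence the $2\times2$ matrix $N$ has a uniformly bounded inverse. Also, by \eqref{eq:errors} and \eqref{eq:int},
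\begin{equation}\label{eq:almost}
|(La,Z_i)|=|(a,LZ_i)|\le C\eps\|a\|_0 .
\end{equation}

\begin{Prop}\label{prop:linear}
Let $k$ be large and $p\in D$. For every bounded $G$-invariant $E$-valued $1$-form $f$ there is a unique pair $(a,c)\in\cX\times\R^2$ with
\begin{equation}\label{eq:linear}
La=f+c_1W_1+c_2W_2,\qquad(a,W_1)=(a,W_2)=0 .
\end{equation}
It satisfies $\|a\|_1+|c|\le C\|f\|_*$.
\end{Prop}

\begin{proof}
We begin with the estimate. Pairing \eqref{eq:linear} with $Z_i$ and using \eqref{eq:gram} and \eqref{eq:almost}, we find $|c|\le C\|f\|_*+C\eps\|a\|_0$. So, if the estimate fails, there are $k_i\to\infty$, $p_i\in D$ and solutions with $\|a_i\|_1=1$ and $\|La_i\|_*\to0$. By Lemma \ref{lem:outer},
\begin{equation}\label{eq:nonzero}
\liminf_{i\to\infty}\ \sup_{r\le\varrho}|a_i|>0 .
\end{equation}

Pick $x_i\in\Sigma_{p_i}$. Complete $y_1,\dots,y_4$ to a chart centred at $x_i$ by the $n-4$ geodesic normal coordinates that correspond to an orthonormal basis of $T_{x_i}\Sigma_{p_i}$. In these charts the metrics converge smoothly, on compact subsets of $\R^n$, to the Euclidean metric. In the inner trivialization the connection is exactly $\bA$. By the interior estimates, a subsequence of $(a_i)$ converges in $C^1_{\rm loc}(\R^n)$ to a solution $a$ of $L_\bA a=0$ with $\|a\|_1\le1$.

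Let $X$ be a Killing field of the $G$-action. The fields $\eps_iX$ are bounded and have covariant derivatives $O(\eps_i)$. Along a subsequence they converge to a constant vector field. Since $\Gamma_{p_i}$ is an orbit, these limits span $\{0\}\times\R^{n-3}$. The group $G^+$ acts trivially on the fibres in the inner trivialization, so the Lie derivative of $a_i$ along $X$ vanishes. Hence the coefficients of $a$ depend only on $y\in\R^3$. By Lemma \ref{lem:kernel}, $a=\sum_{\alpha=1}^4\lambda_\alpha\bZ_\alpha$.

Now take $g\in G$ with $s_g=-1$. Write $R:=R_g$ and $(\tau_1,\dots,\tau_4):=(1,1,-1,-1)$. The functions $u_\alpha:=a_i(\grad y_\alpha)$ on $U'$ depend only on $y$, and invariance under $g$ gives
\[
u_\alpha(Ry)=-\tau_\alpha Ru_\alpha(y).
\]
The coefficients of $a$ inherit this relation. Those of $\bZ_1$ and $\bZ_2$ satisfy it, while those of $\bZ_3$ and $\bZ_4$ satisfy it with the opposite sign. Thus $\lambda_3=\lambda_4=0$. By \eqref{eq:coarea}, the orthogonality conditions pass to the limit and give $\lambda_1=\lambda_2=0$. So $a=0$. Since $|a_i|$ depends only on $y$ on $U'$, this contradicts \eqref{eq:nonzero}.

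Finally, on invariant forms the map
\[
(a,c)\mapsto\big(La-c_1W_1-c_2W_2,\ (a,W_1),\ (a,W_2)\big)
\]
from $W^{2,2n}\times\R^2$ to $L^{2n}\times\R^2$ is a compact perturbation of the isomorphism $(a,c)\mapsto(\nabla^*\nabla a+a,c)$. It is injective by the estimate, and hence bijective.
\end{proof}

\section{The general case}\label{sec:general}

We first solve the gauge-fixed equation up to the two multipliers.

\begin{Lem}\label{lem:fixed}
There is $C_1>0$ such that, for large $k$ and every $p\in D$, the problem
\begin{equation}\label{eq:projected}
\cE+La+Q(a)=c_1W_1+c_2W_2,\qquad(a,W_1)=(a,W_2)=0
\end{equation}
has a unique solution $(a,c)\in\cX\times\R^2$ with $\|a\|_1\le C_1k^{-3/4}$. For fixed $k$, the map $p\mapsto c(p)$ is continuous.
\end{Lem}

\begin{proof}
Since $r\le C/\eps$, \eqref{eq:errors} gives $\|\cE\|_*\le C\eps^{3/4}$. Multiples of $\hy$ commute, so
\[
|[u,u']|\le|u^\perp|\,|u'|+|u|\,|u'^\perp| .
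\]
Consequently, if $\|a\|_1,\|\tilde a\|_1\le1$, then
\begin{equation}\label{eq:Q}
|Q(a)-Q(\tilde a)|\le Ce^{-\gamma r}\big(\|a\|_1+\|\tilde a\|_1\big)\|a-\tilde a\|_1 .
\end{equation}
Consider the map that sends $a$ to the solution of \eqref{eq:linear} with $f=-\cE-Q(a)$. For a suitable $C_1$ and large $k$, Proposition \ref{prop:linear} and \eqref{eq:Q} show that it is a contraction of the closed ball $\|a\|_1\le C_1k^{-3/4}$ in the space of invariant $C^1$ forms. This proves existence and uniqueness.

Fix $k$. The adjoint bundles for $p\in D$ form a smooth $G$-equivariant bundle over $M\times D$. We identify them with one another by parallel transport along the radii of $D$, using a $G$-invariant $SO(3)$-connection. The data in \eqref{eq:projected} then depend continuously on $p$ in $C^\infty$. If $p_i\to p$, the solutions $(a(p_i),c(p_i))$ are bounded in $W^{2,2n}\times\R^2$. Each subsequence has a further subsequence that converges in $C^1\times\R^2$ to a solution for the parameter $p$. The bound on $\|a\|_1$ is preserved, because the weights and the splittings converge at every point outside $\Gamma_p$. By uniqueness, $c(p_i)\to c(p)$.
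\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
We pair \eqref{eq:projected} with $Z_1$ and $Z_2$. By \eqref{eq:almost} and \eqref{eq:Q}, $(La,Z_j)=O(\eps^{7/4})$ and $(Q(a),Z_j)=O(\eps^{3/2})$. Together with \eqref{eq:force}, this gives
\[
-\frac1{4\pi\eps}\,S_pN\,c(p)=\nabla\log v(p)+O(k^{-1/2})\qquad\text{uniformly on }D .
\]
The left-hand side is continuous in $p$. The only zero of $\nabla\log v$ in $D$ is $p_0$, and it is nondegenerate. By the Brouwer degree, for large $k$ there is $p_k\in D$ with $c(p_k)=0$, and $p_k\to p_0$.

We take $p=p_k$ and set $P_k:=P_{k,p_k}$ and $A_k:=A+a$. The form $a$ solves the elliptic system $La=-\cE-Q(a)$, so it is smooth. With $\xi:=d_A^*a$, identity \eqref{eq:expand} reads
\[
d_{A_k}^*F_{A_k}+d_{A_k}\xi=0 .
\]
The two terms are orthogonal in $L^2$, because $(F_{A_k},[F_{A_k},\xi])=0$. Hence both vanish, and $A_k$ solves \eqref{eq:YM}.

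At a point of $\Gamma_{p_k}$, \eqref{eq:model} gives $F_{A_k}(\grad y_i,\grad y_4)=\frac13e_i+O(\eps^{3/4})$ for $i=1,2,3$. These values span $\mathfrak{su}(2)$, so $A_k$ is irreducible.

To prove \eqref{eq:conc}, we pair the equation for $a$ with $a$. By \eqref{eq:L}, Proposition \ref{prop:approx}, \eqref{eq:Q} and \eqref{eq:int},
\begin{align*}
\int_M|\nabla a|^2d\nu&\le\int_M\big(|\cE||a|+|Q(a)||a|+C|F_A||a|^2\big)\,d\nu\\
&\le C\int_M\big(\eps^{7/4}\rr^{-9/4}+\eps^{9/4}e^{-\gamma r}+\eps^{3/2}\rr^{-5/2}\big)\,d\nu\le C\eps .
\end{align*}
As $|[a,a]|\le C\eps^{3/2}e^{-\gamma r}$, it follows that $\int_M|F_{A_k}-F_A|^2d\nu\le C\eps$. By \eqref{eq:model}, \eqref{eq:coarea} and the bound $|F_A|\le C\rr^{-2}$, we conclude that
\[
\frac12\int_M|F_{A_k}|^2d\nu\to4\pi,\qquad\int_{\{r\ge\eps^{-1/2}\}}|F_{A_k}|^2d\nu\to0 .
\]
In the original metric, the coarea formula gives $\vol(\Gamma_p)\,|d\psi|_{\Gamma_p}=2\pi v(p)$. Therefore the measure $|F_{A_k}|^2d\!\vol$ of the original metric equals $2\pi k\,v(p_k)$ times the measure $|F_{A_k}|^2d\nu$ of the rescaled one. So every weak limit of the left-hand side of \eqref{eq:conc} has mass $8\pi^2v(p_0)$, is supported on $\Gamma_{p_0}$, and is $G^+$-invariant. Since $\Gamma_{p_0}$ is an orbit, \eqref{eq:conc} follows.

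Finally, the sets $U'$ and $M\setminus\Gamma_{p_k}$ and the transition function $h$ are invariant under $\ker\sigma$. Thus $P_k$ is pulled back from $M/\ker\sigma$.
\end{proof}

\section{The classical spaces}\label{sec:classical}

In this section all metrics are the original ones. We use unit vectors as homogeneous coordinates, and we compute gradients and volumes on the unit sphere that lies over each projective space. In each case $\sigma$ is defined by the transformation law of $\psi$.

\begin{Lem}\label{lem:examples}
Each space in Theorem \ref{th:main} satisfies (G1)--(G4), with data for which the bundles $P_k$ are trivial.
\end{Lem}

\begin{proof}
All these spaces have positive Ricci curvature. For the spheres and the projective spaces we shall find that $\log v$ is defined on a bounded convex open set, has negative definite Hessian, and tends to $-\infty$ at the boundary. We let $p_0$ be its maximum point and $\cB$ a small ball around $p_0$. This gives (G4).

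Let $\mathcal T\subset U(2)$ be generated by the diagonal matrices and the swap $(z_1,z_2)\mapsto(z_2,z_1)$. For the spheres and for $\C P^m$ we take
\[
\psi:=\arg(z_1\bar z_2),\qquad\Psi_3:=|z_1|^2-|z_2|^2 .
\]
Diagonal matrices translate $\psi$ and fix $\Psi_3$, while the swap changes the sign of both. With $\theta_j=\arg z_j$, the field $\grad\psi=|z_1|^{-2}\partial_{\theta_1}-|z_2|^{-2}\partial_{\theta_2}$ is tangent to the $G^+$-orbits. This gives (G3). Condition (G2) is immediate from the formulas below.

\emph{The sphere $S^n$, $n\ge6$.} Write points as $(z_1,z_2,z_3,z')\in\C^2\times\R\times\R^{n-4}$. Let $G:=\mathcal T\times SO(n-4)$ and $(\Psi_1,\Psi_2):=(z_3,|z'|^2)$. Then $\Sigma_p$ is the product of a circle of radius $(1-p_1^2-p_2)^{1/2}$ and an $(n-5)$-sphere of radius $p_2^{1/2}$. Hence
\[
v(p)^2=C\,(1-p_1^2-p_2)\,p_2^{\,n-5}\qquad\text{on }\{p_2>0,\ p_1^2+p_2<1\}.
\]

\emph{The sphere $S^5$.} Now $z'\in\R$. Let $G:=\mathcal T$ and $(\Psi_1,\Psi_2):=(z_3,z')$. Then $v(p)^2=4\pi^2(1-|p|^2)$ on the unit disc.

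\emph{The space $\C P^m$.} Use the coordinates $(z_1,z_2,z_3,z')\in\C^3\times\C^{m-2}$. Let $G:=\mathcal T\times U(1)\times U(m-2)$ and $(\Psi_1,\Psi_2):=(|z_3|^2,|z'|^2)$. The preimage of $\Sigma_p$ in $S^{2m+1}$ is the product of two circles and a $(2m-5)$-sphere. On the triangle $\{p_1,p_2>0,\ p_1+p_2<1\}$ we get
\[
v(p)^2=C\,(1-p_1-p_2)\,p_1\,p_2^{\,2m-5}.
\]

\emph{The space $\HH P^m$.} Use the coordinates $(q_1,q_2,z')\in\HH^2\times\HH^{m-1}$, with scalars acting on the right. Let
\[
G:=\big(U(1)\cup jU(1)\big)\times U(1)\times Sp(m-1)
\]
act on the left. The quaternion $q:=q_1\bar q_2$ is well defined on $\HH P^m$. Write $qi\bar q=\Psi_3\,i+\zeta j$ with $\Psi_3\in\R$ and $\zeta\in\C$, and put
\[
(\Psi_1,\Psi_2):=(|q_1|^2,|q_2|^2),\qquad\psi:=\arg\zeta .
\]
In the first factor of $G$, the element $e^{i\theta}$ maps $(\Psi_3,\zeta)$ to $(\Psi_3,e^{2i\theta}\zeta)$, and $j$ maps it to $(-\Psi_3,\bar\zeta)$. The second factor is transitive on the fibres of the Hopf map $q\mapsto qi\bar q$. The map $\Psi$ is a submersion where $q_1,q_2,z',\zeta\ne0$. This gives (G2).

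Next consider the product of spheres
\[
Y:=S^3(\sqrt{p_1})\times S^3(\sqrt{p_2})\times S^{4m-5}(\sqrt{1-p_1-p_2}).
\]
The map $qi\bar q/|q|^2\colon Y\to S^2$ is a submersion that dilates all horizontal vectors by the factor $\ell:=2(p_1^{-1}+p_2^{-1})^{1/2}$. The function $\psi$ is its longitude, and $\Psi_3|_Y$ is a function of its latitude. Moreover $\grad\psi$ is tangent to $Y$, since $\psi$ is unchanged when $q_1$, $q_2$ and $z'$ are multiplied by positive numbers. This gives (G3). The preimage of $\Sigma_p$ is a fibre of this submersion, of volume $\ell^2\vol(Y)/4\pi$. On the same triangle as before,
\[
v(p)^2=C\,p_1p_2\,(p_1+p_2)^2(1-p_1-p_2)^{4m-5}.
\]

\emph{Triviality of $P_k$.} In all these cases except $S^5$, the last factor $K$ of $G$ lies in $\ker\sigma$ and is transitive on the spheres $|z'|=\mathrm{const}$. The space $M/K$ is contractible, as one sees by shrinking the coordinates other than $z'$ to zero. Since $P_k$ is pulled back from $M/K$, it is trivial.

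For $S^5$, the group $\ker\sigma$ is the circle of scalars acting on $\C^2$, and the orbit space is homeomorphic to $S^4$. Over this $S^4$, the bundle is obtained by gluing two trivial bundles along a hypersurface $S^2\times S^1$ by the map $(\hy,\psi)\mapsto\exp(k\psi\hy)$. This map has degree $\pm k$, so the second Chern number is even. Every element of $\pi_5(S^4)$ is a suspension. Pulling back is therefore a homomorphism $\Z=\pi_4(BSU(2))\to\pi_5(BSU(2))=\Z/2$, and $P_k$ is trivial.

\emph{The groups.} Consider the Riemannian submersions
\[
SO(n+1)\to S^n,\qquad SU(m+1)\to\C P^m,\qquad Sp(m+1)\to\HH P^m .
\]
In the second case replace $G$ by $G\cap SU(m+1)$, which induces the same isometries of $\C P^m$. Let $G$ act on the total space by left translations, and let the isotropy group of the base point act by right translations. The product of these two groups satisfies (G1)--(G3) with the pull-backs of $\Psi$ and $\psi$. All fibres have the same volume, so $v$ is only multiplied by a constant. The bundles $P_{k,p}$ are pulled back from the base, and hence they are trivial.
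\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:general} to the data of Lemma \ref{lem:examples}. By \eqref{eq:conc}, $\YM(A_k)/k\to8\pi^2v(p_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) A non-abelian compact connected Lie group receives a homomorphism from $SU(2)$ with injective differential. It maps $A_k$ to a non-flat Yang--Mills connection. For an abelian group, the curvature of a Yang--Mills connection is a harmonic $2$-form on $S^n$, and so it vanishes.

(b) Let $\widetilde A_k$ be the pull-back of $A_k$ under $x\mapsto x/|x|$. It solves \eqref{eq:YM} on $\R^{n+1}\setminus\{0\}$, and for every $\rho>0$
\[
\rho^{3-n}\int_{B_\rho}\frac12|F_{\widetilde A_k}|^2\,dx=\frac{\YM(A_k)}{n-3}.
\]
Thus the origin is a singular point, and its density tends to infinity with $k$. The tensor $T$ in \eqref{eq:stress} is divergence free away from the origin. Cutting off a test vector field inside $B_\rho$ changes $\int\langle T,\nabla V\rangle\,dx$ by $O(\rho^{n-4})$. Hence $T$ is divergence free on $\R^{n+1}$ in the sense of distributions, which means that $\widetilde A_k$ is stationary.
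\end{proof}

\end{document}
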